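\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem*{corr}{Corollary}

\def\eps{\varepsilon}
\def\KK{\mathcal{K}}
\def\Qbar{\overline{\mathbb{Q}}}
\def\hh{\hat{h}}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\avg}{avg}

\numberwithin{equation}{section}

\begin{document}

\title{Symmetric discriminants and small points on hyperelliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend de Jong's formulas for the invariant $\chi$ of a hyperelliptic curve
from Weierstrass points to arbitrary points, and to every characteristic. From
the extended formulas we derive an effective Bogomolov theorem for
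hyperelliptic curves over $\Qbar$ that is optimal up to absolute constants. The
least essential minimum of the N\'eron-Tate height in genus $g$ is
$\frac14\log(g/\log g)+O(1)$. Below this level there are $O((1+t)e^{4t})$
non-Weierstrass points of height at most $t$, and this order is attained. We
also show that a subgroup of rank $r\le 0.98g$ of the jacobian contains
$O(1+r)$ non-Weierstrass points of the curve.
\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}

Let $X$ be a hyperelliptic curve of genus $g\ge2$ with involution $\sigma$ and
dualising sheaf $\omega$. Suppose first that the ground field $K$ is
$\mathbb{R}$, $\mathbb{C}$, or complete for a discrete valuation, and write
$(,)_a$ for Zhang's admissible pairing \cite{zh1}. R.~de Jong \cite{dj1}
studied a real invariant $\chi(X)$, for which he proved the following.
\begin{itemize}
\item[(a)] On the moduli stack of smooth hyperelliptic curves over
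$\mathbb{Z}$, the bundle $(2g+1)\la\omega,\omega\ra$ has a nowhere vanishing
section $q$ whose admissible norm satisfies $-\log|q|_a=(2g-2)\chi(X)$.
\item[(b)] If $\operatorname{char}K\ne2$ and $w_1,\ldots,w_{2g+2}$ are the
Weierstrass points, then
$\chi(X)=-2g\bigl(\log|2|+\sum_{k\ne i}(w_i,w_k)_a\bigr)$ for each $i$.
\item[(c)] If $\operatorname{char}K\ne2$, then
$(w_i-w_j,w_k)_a=-\frac12\log|\ell_{ijk}|$, where the $\ell_{ijk}$ are the
symmetric roots of Gu\`ardia \cite{gu}.
\end{itemize}
By \cite{ya} and \cite{dj3} the invariant $\chi$ equals the invariant $\varphi$
of \cite{zh2}. Over a global field, the sum of the local $\chi$'s is
$\frac{2g+1}{2g-2}(\omega,\omega)_a$, so that $\chi$ governs the effective
Bogomolov conjecture for $X$.

Our first aim is to remove both the restriction to Weierstrass points and the
restriction on the characteristic. Choose an equation $y^2+p_1(x)y=p_2(x)$ of
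$X$ with $\deg p_i\le i(g+1)$. Put $f=p_1^2+4p_2$, viewed as a binary form of
degree $2g+2$, and let $\Delta=2^{-4g-4}\operatorname{disc}f$. This is an
integral polynomial in the coefficients, non-zero as $X$ is smooth \cite{liu}.
Let $R$ be the ramification divisor of $x$, which has degree $2g+2$ in every
characteristic, and put $f_1=p_2'-p_1'y$. For Weierstrass points $w,w'$ and
non-Weierstrass points $P,Q$ on the affine curve, with $w\ne w'$ and
$x(P)\ne x(Q)$, we define:
\[
D(w,w')=\frac{(x(w)-x(w'))^{2g(2g+1)}\,\Delta}{(f_1(w)f_1(w'))^{2g+1}}\,,\qquad
D(P,Q)=\frac{(x(P)-x(Q))^{(2g+1)(2g+2)}\,\Delta}{(f(x(P))f(x(Q)))^{2g+1}}\,.
\]
Away from characteristic $2$ these are, up to sign and a power of $2$,
\emph{symmetric discriminants}: one moves the two given points of
$\mathbb{P}^1$ to $0$ and $\infty$, scales the remaining branch points so that
their product is $1$, and takes their discriminant.

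\begin{thmA}
In every characteristic, and for all $w,w',P,Q$ as above, one has:
\begin{align*}
\textup{(i)}\quad \chi(X)&=-2g(2g+1)(w,w')_a-\tfrac12\log|D(w,w')|\,,\\
\textup{(ii)}\quad \chi(X)&=2g\bigl((P,\sigma P)_a-(P,R)_a\bigr)\,,\\
\textup{(iii)}\quad \chi(X)&=g(2g+1)\Bigl((P+\sigma P,Q)_a-\frac{(P+Q,R)_a}{g+1}\Bigr)
+\frac{g}{2g+2}\log|D(P,Q)|\,.
\end{align*}
\end{thmA}

If $\operatorname{char}K\neq2$, formula (i) is implicit in \cite{dj1} and
contains (c), while (b) is the limit of (ii) as $P$ tends to $w_i$. Over
$\mathbb{C}$, formulas closely related to (i) and (ii) can be found in
\cite{dj4} and \cite{wi1}.

Our main purpose is to show that Theorem A leads to the optimal form of the
effective Bogomolov conjecture for hyperelliptic curves over $\Qbar$. For a
divisor $D$ of degree zero let $\hh(D)=-(D,D)_a$, divided by the degree of the
ground field. This is the absolute N\'eron-Tate height attached to $2\Theta$.
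Put $\hh(P)=\hh(P-w)$ for any Weierstrass point $w$, and let $e(X)$ be the
essential minimum of $\hh$ on $X(\Qbar)$. Zhang \cite{zh1} proved that
$e(X)\ge(\omega,\omega)_a/(4g-4)$. The best bound in the literature, due to
R.~Wilms \cite{wi2}, combines this with a lower bound for $\chi$ at the infinite
places, and reads:
\[
e(X)\ge\frac{g}{8g+4}\Bigl(\frac12+\cdots+\frac1g\Bigr)=\frac18\log g+O(1)\,.
\]
The number of points with height below a fixed fraction of this bound is
$O(g^{17/3})$, by work of J.~Yu, X.~Yuan and S.~Zhou \cite{yyz}. Write
$\Phi(t)=(1+t)e^{4t}$.

\begin{thmB}
There is an absolute constant $C$ with the following property. Let $X$ be a
hyperelliptic curve of genus $g$ over $\Qbar$, let $\alpha$ be a divisor of
degree one on $X$, and let $t\ge0$ satisfy $C\Phi(t)\le g$. Then at most
$C\Phi(t)$ non-Weierstrass points $P\in X(\Qbar)$ have $\hh(P-\alpha)\le t$.
\end{thmB}

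Both the range of $t$ and the bound are best possible, including the factor
$1+t$.

\begin{thmC}
There is an absolute constant $C$ such that:
\begin{itemize}
\item[(i)] for every $g\ge2$, some hyperelliptic curve of genus $g$ over $\Qbar$
has infinitely many points with $\hh(P)\le\frac14\log(g/\log g)+C$;
\item[(ii)] for every $t\ge C$, there are hyperelliptic curves over $\Qbar$ of
arbitrarily large genus with at least $\Phi(t)/C$ non-Weierstrass points
satisfying $\hh(P)\le t$.
\end{itemize}
\end{thmC}

\begin{corr}
As $X$ runs over the hyperelliptic curves of genus $g$ over $\Qbar$, one has:
\[
\inf_X e(X)=\tfrac14\log g-\tfrac14\log\log g+O(1)\,.
\]
\end{corr}

The same estimates control points of larger height as well.

\begin{thmD}
There is an absolute constant $C$ with the following property. Let $X$ be a
hyperelliptic curve of genus $g\ge2$ over an algebraically closed field of
characteristic zero, let $\alpha$ be a divisor of degree one, and let $\Gamma$
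be a subgroup of finite rank $r$ of the jacobian. The number of non-Weierstrass
points $P$ with $P-\alpha\in\Gamma$ is at most $C\,2^r$. It is at most
$C(1+r)$ if $r\le0.98g$.
\end{thmD}

The linear bound has the right order, as any $r$ points lie in a group of rank
at most $r$. For comparison, M.~Stoll \cite{st} bounds the number of
$\mathbb{Q}$-rational points by $O((1+r)g)$ when the Mordell-Weil rank $r$ is at
most $g-3$, and \cite{yyz} gives $10^{13}g^8(1+5/(4\sqrt g))^r$ for all curves.
Theorem D relies on two results of the preprint \cite{yyz}; Theorems A, B and C
do not. We have not computed the constants $C$, and we do not obtain a linear
bound for all $r$.

The idea behind Theorem B is that $\log|D(P,Q)|$ sums to zero over the places,
and that formulas (ii) and (iii) tie it to a local height. We compare both with
harmonic measure on the complement of small discs around the branch points.
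Averaging Green's functions over pairs of points goes back to Faltings and
Elkies, and is the basis of \cite{lsw} and \cite{yyz}. Regularising points by
measures on small discs is a device of \cite{frl}, and our decomposition of the
logarithm into balls follows \cite{fl}. Proposition~\ref{arch} is a relative of
the classical inequalities of Lavrentiev and Goluzin for the conformal radii of
disjoint domains.

Theorem A is proved in Section~\ref{formulas}. Sections~\ref{harmonic} and
\ref{mainest} contain the local estimates, and Theorems B, C and D are proved in
Sections~\ref{small}, \ref{lattes} and \ref{rank}. We put $N=2g+2$ throughout.
The letter $C$ denotes a positive absolute constant, which may change from one
occurrence to the next, and constants implied by $O$ are absolute. Over a number
field $F$, the symbol $\sum_v$ includes the weights
$[F_v:\mathbb{Q}_v]/[F:\mathbb{Q}]$, the absolute values extend the usual ones
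on $\mathbb{Q}$, and global pairings are normalised accordingly.

\section{Admissible pairing at arbitrary points}\label{formulas}

Let $S$ be an integral scheme and let $X\to S$ be a smooth hyperelliptic curve
whose ramification divisor is a sum $R=w_1+\cdots+w_N$ of sections. Consider
$\mathbb{Q}$-linear combinations of Deligne pairings of $\omega$ and of
sections. We write $M\equiv M'$ if a positive multiple of $M-M'$ has a
trivialisation whose admissible norm is $1$ at every $\bar K$-valued point of
$S$, for every $K$ as in the Introduction. Put
$\varpi=\la\omega,\omega\ra/(4g(g-1))$.

\begin{lem}\label{relations}
Let $P,Q$ be sections, and let $w,w'$ be among the $w_k$. Then:
\begin{gather*}
\la w,\omega\ra\equiv-\la w,w'\ra\equiv\varpi\,,\qquad
\la P,\omega\ra\equiv(2g-2)\la P,w\ra+(2g-1)\varpi\,,\\
\la P+\sigma P,Q\ra\equiv2\la P+Q,w\ra+2\varpi\,,\qquad
\la P,\sigma P\ra\equiv N\la P,w\ra+(2g+1)\varpi\,.
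\end{gather*}
\end{lem}

\begin{proof}
Adjunction gives $\la P,P\ra\equiv-\la P,\omega\ra$, see \cite{zh1}, and
functoriality gives $\la\sigma P,w\ra\equiv\la P,w\ra$. If $L$ is trivial on the
fibres, its admissible metric is constant along them, so that $L$ together with
its metric is a pullback from $S$. Hence $\la L,L'\ra\equiv0$ for each $L'$ of
degree zero. Take $L=\omega-(2g-2)w$, and let $L'$ be successively $L$, $w'-w$
and $P-w$. This gives the first line. Taking $L=P+\sigma P-2w$ and $L'=Q-w$
gives the next relation. The last one follows on putting $Q=P$.
\end{proof}

Assume for the moment that $\operatorname{char}K\ne2$, and let
$a_1,\ldots,a_N$ be the branch points. For distinct $x,x'$ outside the branch
locus we put:
\begin{equation}\label{defK}
\KK(x,x')=-\avg_{k\ne l}\log\Bigl|\frac{(x-x')(a_k-a_l)}{(x-a_l)(a_k-x')}\Bigr|\,,
\end{equation}
where $\avg$ denotes the arithmetic mean. This does not depend on the
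coordinate. Multiplying out the cross-ratios gives:
\begin{equation}\label{KD}
N(N-1)\,\KK(x(P),x(Q))=-\log|4^ND(P,Q)|\,.
\end{equation}

\begin{proof}[Proof of Theorem A]
Averaging the relations of Lemma~\ref{relations} over $w$ gives:
\[
-\la w,w'\ra\equiv\varpi\,,\quad
\la P,\sigma P\ra-\la P,R\ra\equiv(2g+1)\varpi\,,\quad
\la P+\sigma P,Q\ra-\frac{\la P+Q,R\ra}{g+1}\equiv2\varpi\,.
\]
Suppose that the sections paired on the left are disjoint. Then each left hand
side has a canonical nowhere vanishing section, and $-\log$ of its norm is the
corresponding combination of admissible pairings. By (a), the section $q$
assigns to $\varpi$ the value $\chi/(2g(2g+1))$. The functions $D$ are units on
$S$ when the sections have distinct finite $x$-coordinates. Here $f_1(w)$ is a
unit by smoothness, since $2y+p_1$ vanishes at $w$. We conclude:
\begin{itemize}
\item[$(*)$] each of (i), (ii), (iii) holds at all $\bar K$-valued points of $S$
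up to an error $c\log|u|$, with $c\in\mathbb{Q}$ and $u$ a unit on $S$.
\end{itemize}

Suppose that $\operatorname{char}K\ne2$. Then $f'(x(w))=4f_1(w)$, and expanding
the symmetric discriminant $d_{ik}$ of $(w_i,w_k)$ in terms of the roots of $f$
gives $2^{4g}d_{ik}=\pm D(w_i,w_k)$. By \cite[(5.2)]{dj1} we have
$q=(2^{4g}d_{ik})^{g-1}q_{ik}^{\otimes 2g+1}$, where
$\log|q_{ik}|_a=4g(g-1)(w_i,w_k)_a$. So (i) follows from (a).

For (ii), apply $(*)$ to the constant family over $S=X_{\bar K}\setminus R$,
with $P$ the tautological section. In a local parameter $z$ at $w_i$ with
$\sigma^*z=-z$, the function $(P,Q)_a+\log|z(P)-z(Q)|$ is continuous across the
diagonal. Hence $(P,\sigma P)_a-(P,w_i)_a\to-\log|2|$ as $P\to w_i$, and by (b)
the error $c\log|u(P)|$ tends to $0$. If $c\ne0$, then $u$ has no zeroes or
poles on $X$ and is therefore constant. So the error vanishes.

For (iii), note that $(P+\sigma P,Q)_a$ is a symmetric function
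$\mathcal{G}(x,x')$ of $x=x(P)$ and $x'=x(Q)$. It differs from $-\log|x-x'|$ by
the sum of a function of $x$ and a function of $x'$. Such terms cancel in
(\ref{defK}), whence:
\[
\KK(x,x')=\mathcal{G}(x,x')-\avg_k\bigl(\mathcal{G}(x,a_k)+\mathcal{G}(x',a_k)\bigr)
+\avg_{k\ne l}\mathcal{G}(a_k,a_l)\,.
\]
We have $\mathcal{G}(x,a_k)=2(P,w_k)_a$, and (b) gives:
\begin{equation}\label{energy}
\avg_{k\ne l}\mathcal{G}(a_k,a_l)=-\frac{\chi/g+\log|4|}{2g+1}\,.
\end{equation}
Together with (\ref{KD}) this yields (iii).

Finally, let $K$ have characteristic $2$. Start from the smooth
$\mathbb{Z}$-scheme that parametrises the equations with $\Delta$ invertible,
together with $P$ and $Q$ if these occur in the formula. Pass to a finite flat
cover on which $R$ splits, and to the open part where the points in the formula
satisfy the stated conditions. Let $S$ be a reduced irreducible component
through the given $\bar K$-point. Then $S$ is flat and of finite type over
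$\mathbb{Z}$. The error $c\log|u|$ of $(*)$ vanishes on $S(\mathbb{C})$ and on
each $S(\Qbar_p)$. If $c\ne0$, it follows that $u$ is locally constant on
$S(\mathbb{C})$, hence an algebraic number, with absolute value $1$ at all
places. So $u$ is a root of unity, and the error vanishes at every point.
\end{proof}

From now on $\operatorname{char}K\neq2$. For non-Weierstrass points we put
$\tau(P,Q)=(P-\sigma P,Q)_a$ and:
\[
\lambda(P)=\frac{g}{g+1}(P,\sigma P)_a+\frac{\chi(X)}{(2g+1)(2g+2)}-\frac{\log|2|}{2g+1}\,.
\]
Substituting (ii) and (iii) of Theorem A, and using (\ref{KD}), we find:
\begin{equation}\label{limit}
2\lambda(P)=\lim_{Q\to P}\bigl(\KK(x(P),x(Q))-\tau(P,Q)\bigr)\,.
\end{equation}
Over a number field, let $P\cdot Q$ be the N\'eron-Tate pairing of $P-w$ and
$Q-w$, so that $P\cdot P=\hh(P)$. Then:
\begin{equation}\label{global}
\sum_v\KK_v(x,x')=0\,,\qquad\sum_v\tau_v(P,Q)=-2\,P\cdot Q\,,\qquad
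\sum_v\lambda_v(P)=\hh(P)\,.
\end{equation}
The first equality is the product formula. The second holds because
$P-\sigma P\sim2(P-w)$. For the third, take admissible degrees in
Lemma~\ref{relations} and use $\sum_v\chi(X_v)=2g(2g+1)\deg\varpi$. Both sides
then equal $2g((P,w)_a+\deg\varpi)$.

\section{Harmonic measure and local heights}\label{harmonic}

Put $\eps=1$ if $K$ is archimedean, and $\eps=0$ otherwise. We use potential
theory on the Riemann sphere or the Berkovich line, and on the analytic curve
$X$ above it. In the non-archimedean case everything takes place on finite
metrised graphs. We refer to \cite{br} and \cite{th}, and to
\cite[Section~2]{dj2} for the link with admissible pairing.

A coordinate on $\mathbb{P}^1$ determines a chordal distance $[x,x']\le1$. For
$\eps=1$ this is the euclidean distance on a sphere of diameter $1$ in
$\mathbb{R}^3$. For measures of total mass zero put
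$(\alpha\,|\,\beta)=-\iint\log[x,x']\,d\alpha\,d\beta$ and
$\|\alpha\|^2=(\alpha\,|\,\alpha)$. This form is independent of the coordinate,
and positive semidefinite on measures with continuous potential.

For $a\in\mathbb{P}^1(\bar K)$ and $0\le r\le1$, let $\beta(a,r)$ be the
probability measure with potential $-\log\max([z,a],r)$, up to an additive
constant. If $\eps=1$ it is supported on the closed ball of radius $r$ about
$a$. If $\eps=0$ it is the Dirac measure at the Berkovich point of that ball.
The measure $\beta(a,1)$ does not depend on $a$, and for $r\le\rho$ we have:
\begin{equation}\label{beta}
\bigl(\beta(a,r)-\beta(a,\rho)\,\big|\,\alpha\bigr)
=\int\log^+\frac{\rho}{\max([z,a],r)}\,d\alpha(z)\,.
\end{equation}

Let $Z$ be a non-empty compact subset of the line, regular for the Dirichlet
problem. Let $G$ be the Green's function of its complement, and let $\tilde G$
be the Green's function of the preimage of this complement in $X$. Both are
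non-negative, with a singularity $-\log|z|$ at the pole.

\begin{lem}\label{decomp}
For non-Weierstrass points $P,Q$ with distinct images $x,x'$ outside $Z$ we
have:
\[
G(x,x')=\tilde G(P,Q)+\tilde G(\sigma P,Q)\,,\qquad
\tau(P,Q)=\tilde G(P,Q)-\tilde G(\sigma P,Q)+V(P,Q)\,.
\]
Here $V$ is a continuous positive semidefinite kernel, and $|V(P,Q)|$ is at most
the maximum of $|\tau(P,\cdot)|$ above $Z$.
\end{lem}

\begin{proof}
The first formula follows from the uniqueness of Green's functions. The function
$\tau(P,\cdot)$ is the $\sigma$-odd potential of $\delta_P-\delta_{\sigma P}$.
Let $\tilde\eta_P$ be the harmonic measure seen from $P$. Then $V(P,\cdot)$ is
the $\sigma$-odd potential of $\tilde\eta_P-\tilde\eta_{\sigma P}$. It agrees
with $\tau(P,\cdot)$ above $Z$ and is harmonic elsewhere, which gives the bound.
Moreover $V(P,Q)=\int V(P,\cdot)\,d\tilde\eta_Q$ is half the mutual energy of
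$\tilde\eta_P-\tilde\eta_{\sigma P}$ and $\tilde\eta_Q-\tilde\eta_{\sigma Q}$.
\end{proof}

Now fix non-Weierstrass points $P_1,\ldots,P_n$ with distinct images
$x_1,\ldots,x_n$. Let $d_k$ be the distance from $a_k$ to the nearest other point
among the $a_l$ and the $x_i$. Put:
\[
r_k=4^{-\eps}d_k\,,\qquad\beta_k=\beta(a_k,r_k)\,,\qquad\nu=\avg_k\beta_k\,.
\]
We take $Z$ to be the support of $\nu$. Let $\eta_i$ be the harmonic measure on
$Z$ seen from $x_i$, and define:
\begin{gather*}
b_i=\eta_i-\nu\,,\qquad e_i=\|b_i\|^2\,,\qquad G_{ij}=G(x_i,x_j)\,,\\
W_0=\frac1{N(N-1)}\sum_k\|\beta_k-\nu\|^2\,,\qquad
W=\frac1{N(N-1)}\sum_k\log\frac1{r_k}\,.
\end{gather*}
Replacing $\nu$ by $\beta(a_k,1)$ can only increase the sum defining $W_0$, so
(\ref{beta}) shows that $0\le W_0\le W$.

\begin{prop}\label{local}
The following statements hold:
\begin{itemize}
\item[(i)] $\KK(x_i,x_j)=G_{ij}+(b_i\,|\,b_j)-W_0$ for $i\ne j$;
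\item[(ii)] $V(P_i,P_i)\le C\eps$ and $e_i\le2\lambda(P_i)+W+C\eps$;
\item[(iii)] $\chi(X)+g\log|4|\le Cg^2W$.
\end{itemize}
\end{prop}

\begin{proof}
By (\ref{defK}), $\KK(x_i,x_j)$ is the mean over $k\ne l$ of
$(\delta_{x_i}-\delta_{a_k}\,|\,\delta_{x_j}-\delta_{a_l})$. By (\ref{beta}) we
may replace $\delta_{a_k},\delta_{a_l}$ by $\beta_k,\beta_l$. The mean then
becomes $(\delta_{x_i}-\nu\,|\,\delta_{x_j}-\nu)-W_0$. The potential of
$\delta_{x_i}-\eta_i$ is $G(x_i,\cdot)$, which vanishes on $Z$, and (i) follows.

The open ball of radius $d_k$ about $a_k$ contains exactly one branch point. On
this ball $X$ is obtained by extracting the square root of a coordinate, so its
preimage is an open disc $X_k$. If $\eps=0$, the support of $\beta_k$ therefore
has a single preimage. This point is fixed by $\sigma$, so $\tau(P_i,\cdot)$
vanishes there, and $V=0$.

If $\eps=1$, identify $X_k$ with $\{|z|<1\}$ so that $\sigma z=-z$. The support
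of $\beta_k$ lifts into $\{|z|\le\frac12\}$. Let $\theta$ be the maximum of
$|\tau(P_i,\cdot)|$ on the latter disc. The function $\tau(P_i,\cdot)$ is odd and
harmonic on $X_k$, so it takes all values in $[-\theta,\theta]$ on each circle
$|z|=\rho$ with $\frac12<\rho<1$. Its Dirichlet integral over the set where
$|\tau(P_i,\cdot)|\le\theta$ is thus at least $\theta^2/C$. That integral equals
$4\pi\theta$, since the flux through each level set is $2\pi$. Hence
$\theta\le C$.

This proves the first half of (ii). Formula (i) remains valid when $x_j$ is
replaced by a point close to $x_i$. So (\ref{limit}) and Lemma~\ref{decomp} give:
\[
2\lambda(P_i)=2\tilde G(\sigma P_i,P_i)-V(P_i,P_i)+e_i-W_0\,,
\]
and the second half follows.

For (iii), let $\mu$ be the image on the line of the admissible measure of $X$,
so that $\mathcal{G}(x,x')=(\delta_x-\mu\,|\,\delta_{x'}-\mu)$. Put
$m_k=\int\log^+(r_k/[z,a_k])\,d\mu(z)$. By (\ref{beta}):
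\[
\avg_{k\ne l}\mathcal{G}(a_k,a_l)=\|\nu-\mu\|^2-W_0-2\avg_k m_k\,.
\]
If $\eps=0$, the admissible measure lives on the minimal skeleton, which misses
the disc $X_k$; hence $m_k=0$. If $\eps=1$, it is at most $1/g$ times the Bergman
form of $X_k$, and the integrand of $m_k$ is at most $2\log(1/|z|)$ and vanishes
for $|z|>\frac12$. Hence $m_k\le C/g\le CW$. Now apply (\ref{energy}).
\end{proof}

\begin{lem}\label{test}
Let $0<\rho\le1$, and let $I$ be a set of indices $k$ with $r_k\le\rho$. Put:
\[
u(z)=\frac1N\sum_{k\in I}\log^+\frac{\rho}{\max([z,a_k],r_k)}\,,\qquad
S=\int u\,d\nu\,.
\]
Then $u(x_i)\le S+\sqrt{Se_i}$ for each $i$.
\end{lem}

\begin{proof}
By (\ref{beta}), $u$ is the potential of
$\alpha=\frac1N\sum_{k\in I}(\beta_k-\beta(a_k,\rho))$. As $u\ge0$ we have
$\|\alpha\|^2=\int u\,d\alpha\le S$. The positive part of $\alpha$ lives on $Z$,
so $u(x_i)-\int u\,d\eta_i=\int G(x_i,\cdot)\,d\alpha\le0$. Finally
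$\int u\,d\eta_i=S+(\alpha\,|\,b_i)\le S+\sqrt{Se_i}$.
\end{proof}

\begin{lem}\label{enlarge}
Let $W'$ be the value of $W$ for a subset of the $x_i$, in the same coordinate.
Then $W\le W'+CN^{-2}\sum_ie_i+C\eps/N$.
\end{lem}

\begin{proof}
Let $d_k'$ be the distances for the subset. The indices $k$ with
$d_k\ge2^{-\eps}d_k'$ contribute $O(\eps/N)$ to $W-W'$. For each other $k$ we
have $d_k=[x_i,a_k]$ for some $i$, and distinct $k$ give distinct $i$. Apply
Lemma~\ref{test} with $I=\{k\}$ and $\rho=2^{-\eps}d_k'$, and put
$L=\log(\rho/r_k)$. The function $u$ vanishes on the support of $\beta_l$ for
$l\ne k$, so $S=L/N^2$. We get $L-\eps\log4\le L/N+\sqrt{Le_i}$, whence
$\log(d_k'/d_k)\le L\le C(e_i+\eps)$.
\end{proof}

\section{Main estimate}\label{mainest}

We keep the notation of Section~\ref{harmonic}. Write $\bar e$ for the mean of
the $e_i$. Write $\bar\KK$, $\bar G$ and $\bar I$ for the means over $i\ne j$ of
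$\KK(x_i,x_j)$, $G_{ij}$ and $-\log[x_i,x_j]$.

We call the coordinate \emph{balanced} if every set of diameter less than
$5^{-\eps}$ contains at most $2n/3$ of the $x_i$. Balanced coordinates exist for
$n\ge3$. If $\eps=1$, move the barycentre of the $x_i$ to the centre of the
sphere by a M\"obius transformation, see \cite{de}. If $\eps=0$, move a centroid
of the tree spanned by the $x_i$ to the Gauss point.

\begin{prop}\label{main}
There is an absolute constant $n_0$ such that, if $n\le N$ is a multiple of
$n_0$ and the coordinate is balanced, then:
\[
W+\bar G\le50\,\bar\KK+C\,\frac{\bar e+\eps}{n}\,.
\]
\end{prop}

\begin{prop}\label{arch}
If $K$ is archimedean, $n\geq 2$ and $1\le L\le n$, then
$\bar e+L\bar G\ge\frac12\log L-C$.
\end{prop}

Both proofs use a decomposition of the logarithm. If $\eps=0$, a \emph{cell of
size} $\rho$ is a closed chordal ball of radius $\rho<1$. If $\eps=1$, it is a
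closed ball of diameter $\rho>0$ in $\mathbb{R}^3$. On the cells of size $\rho$
we take the counting measure, respectively Lebesgue measure on the centres,
normalised so that the cells containing a given point have mass $1$. Integrating
against $d\rho/\rho$ gives a measure $dU$ on the set of all cells $U$. A cell is
\emph{small} if its size is less than $5^{-\eps}$.

The cells of size $\rho$ containing two points at distance $d$ have mass
$\psi(d/\rho)$. Here $\psi$ vanishes on $(1,\infty)$, and on $[0,1]$ it is $1$ if
$\eps=0$, and $1-\frac32s+\frac12s^3$ if $\eps=1$. The following facts are
immediate:
\begin{itemize}
\item[(C1)] the small cells containing $x$ and $x'$ have measure
$-\log[x,x']+O(\eps)$;
\item[(C2)] for $\rho\le1$, the cells of size less than $\rho$ containing $x$ and
$x'$ have measure between $\frac14\log^+(2^{-\eps}\rho/[x,x'])$ and
$\log^+(\rho/[x,x'])$;
\item[(C3)] if $\eps=1$, the cells of size at least $\rho/40$ which meet a given
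chordal ball of radius $\rho$ without containing it have measure $O(1)$.
\end{itemize}
Let $n_U$ and $N_U$ be the number of points $x_i$ and $a_k$ in $U$.

\begin{lem}\label{blocks}
If $T\ge2$ divides $n$, then:
\[
\frac1n\int_{\mathrm{small}}(n_U-T+1)^+\,dU-\bar I
\le\frac{n-1}{T-1}\,\bar G+\frac{n}{n-1}\,\bar e\,.
\]
The same holds for any subset of the $x_i$ and in any coordinate, with $Z$ and
$\nu$ kept fixed.
\end{lem}

\begin{proof}
Partition the $x_i$ into blocks by repeatedly removing $T$ of the remaining
points with least possible diameter. Let $\delta_i$ be the diameter of the block
of $x_i$. A cell of size $\rho$ contains at most $T-1$ points with
$\delta_i>\rho$. Indeed, $T$ such points would all have been available when the
first of them was removed. Hence the integral is at most
$\sum_i\log(1/\delta_i)$.

For $i\ne j$, put $c_{ij}=1/(T-1)$ if $x_i,x_j$ lie in the same block, and
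$c_{ij}=0$ otherwise. Then $n$ times the left hand side is at most:
\[
-\sum_{i\ne j}\Bigl(c_{ij}-\frac1{n-1}\Bigr)\log[x_i,x_j]
=\sum_{i\ne j}\Bigl(c_{ij}-\frac1{n-1}\Bigr)\bigl(G_{ij}+(b_i\,|\,b_j)\bigr)\,.
\]
The equality follows from Proposition~\ref{local}(i), since the symmetric matrix
of coefficients has zero row sums. Now use $G_{ij}\ge0$ and
$2(b_i\,|\,b_j)\le e_i+e_j$, together with:
\begin{equation}\label{psd}
-\sum_{i\ne j}(b_i\,|\,b_j)\le\sum_ie_i\,.
\end{equation}
\end{proof}

\begin{proof}[Proof of Proposition~\ref{main}]
Put $T=4000$, and let $n$ be a multiple of $4800T^2$. Write $p=n_U/n$ and
$s=N_U/N$. A small cell is \emph{light} if $n_U<6T$, and \emph{heavy} otherwise.
We introduce the following finite non-negative quantities:
\begin{gather*}
A_1=\int_{\mathrm{light}}\frac{n_U(n_U-1)}{n(n-1)}\,dU\,,\quad
A_2=\int_{\mathrm{light},\,N_U\ge2}s^2\,dU\,,\quad
A_3=\int_{\mathrm{heavy}}(p-s)^2\,dU\,,\\
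M=\int_{\mathrm{light}}ps\,dU\,,\qquad H=\int_{\mathrm{heavy}}p\,dU\,.
\end{gather*}
Since $n\le N$, a cell with $N_U=1$ and $n_U\ge1$ has $s\le p$. Thus:
\begin{equation}\label{lightsq}
\int_{\mathrm{light},\,n_U+N_U\ge2}s^2\,dU\le A_2+M\,.
\end{equation}
On heavy cells we have:
\begin{equation}\label{heavys}
s\le2p+\frac{(p-s)^2}{4p}\le2p+\frac{n(p-s)^2}{24}\,.
\end{equation}
We abbreviate $\xi=(\bar e+\eps)/n$.

\emph{Step 1: bounds for $\bar\KK$ and $W$.} The cells of size less than $\rho$
containing $x$ and $x'$ have measure $-\log[x,x']$ plus a term independent of
$x,x'$. This is exact for $\eps=0$ and $\rho=1$, and holds up to $o(1)$ for
$\eps=1$ and $\rho\to\infty$. So (\ref{defK}) gives $\bar\KK=\int\kappa\,dU$,
where:
\[
\kappa=\frac{n_U(n_U-1)}{n(n-1)}-2ps+\frac{N_U(N_U-1)}{N(N-1)}
=(p-s)^2-\frac{p(1-p)}{n-1}-\frac{s(1-s)}{N-1}\,.
\]
On light cells we use the first expression, whose last term is at least $s^2/2$
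if $N_U\ge2$. On heavy cells the second expression and (\ref{heavys}) give
$\kappa\ge\frac12(p-s)^2-6p/n$. The remaining cells with $\kappa\ne0$ have
measure $O(\eps)$ by (C3), and $\kappa\ge-1/n$ on them. Hence:
\begin{equation}\label{one}
\bar\KK\ge A_1+\tfrac12A_2+\tfrac12A_3-2M-6H/n-C\xi\,.
\end{equation}
By (C1), $\log(1/r_k)$ is at most $C\eps$ plus the measure of the small cells
with $n_U+N_U\ge2$ that contain $a_k$. Summing over $k$ and using
(\ref{lightsq}) and (\ref{heavys}), we find:
\begin{equation}\label{two}
W\le2(A_2+M)+A_3+4H/n+C\xi\,.
\end{equation}

\emph{Step 2: heavy cells.} The integral in Lemma~\ref{blocks} is at least
$\frac56nH$. As the coordinate is balanced, (C1) gives
$\bar I\le A_1+\frac23H+C\eps$. The lemma therefore yields:
\begin{equation}\label{three}
H/n\le6A_1/n+12\,\bar G/T+C\xi\,.
\end{equation}

\emph{Step 3: light cells.} We claim that:
\begin{equation}\label{four}
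M\le A_2/8+C\xi\,.
\end{equation}
Let $R_i$ be the least radius for which the closed ball about $x_i$ contains at
least $6T$ of the $x_j$. Put $\rho_i=40^{-\eps}R_i$ and
$I_i=\{k:[x_i,a_k]<\rho_i\}$. Each $k$ lies in fewer than $6T$ of the sets $I_i$.
To see this, choose among the indices concerned the one with largest $R_i$; all
the corresponding points are at distance less than $R_i$ from $x_i$.

Now $nM$ is the sum over $i$ of the integral of $s$ over the light cells
containing $x_i$. Put $\theta=1/(200T)$. The light cells containing $x_i$ of size
at least $\rho_i$ have measure $O(\eps)$, by (C3) and the definition of $R_i$. On
these we use $s\le\theta ns^2+1/(\theta n)$ if $N_U\ge2$, and $s\le1/n$
otherwise. Their total contribution to $nM$ is at most $6T\theta nA_2+C\eps$.

Let $u_i$ and $S_i$ be as in Lemma~\ref{test}, for $I=I_i$ and $\rho=\rho_i$. By
(C2), the cells containing $x_i$ of size less than $\rho_i$ contribute at most
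$u_i(x_i)\le S_i+\sqrt{S_ie_i}$. Moreover:
\[
S_i\le\frac1{N^2}\sum_{k\in I_i}\sum_l\log^+\frac{4^{\eps}\rho_i}{\max([a_k,a_l],d_k)}\,.
\]
By (C2), each logarithm is at most $4$ times the measure of the cells of size
less than $8^\eps\rho_i$ that contain $a_k$ and $a_l$ and have $n_U+N_U\ge2$. For
$l=k$ we use here the nearest neighbour of $a_k$. These cells are small, and lie
at distance less than $R_i$ from $x_i$, so they are light. By (\ref{lightsq}) we
obtain $\sum_iS_i\le24T(A_2+M)$. Altogether:
\begin{align*}
nM&\le6T\theta nA_2+C\eps+24T(A_2+M)+\sqrt{24T(A_2+M)\,n\bar e}\\
&\le6T\theta nA_2+2\theta n(A_2+M)+C(\bar e+\eps)\,,
\end{align*}
where we used $24T\le\theta n$. This proves (\ref{four}).

\emph{Step 4: conclusion.} Put $A=A_1+A_2+A_3$. Substituting (\ref{three}) and
(\ref{four}) into (\ref{one}) and (\ref{two}) gives:
\[
A\le4\bar\KK+288\,\bar G/T+C\xi\,,\qquad W\le3A+48\,\bar G/T+C\xi\,.
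\]
Proposition~\ref{local}(i) and (\ref{psd}) give $\bar G\le\bar\KK+W+2\xi$. Hence:
\[
W+\bar G\le\bar\KK+2W+2\xi\le25\,\bar\KK+1824\,\bar G/T+C\xi\,.
\]
As $1824/T<\frac12$ and $W,\bar G\geq0$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{arch}]
We use the logarithmic Hardy-Littlewood-Sobolev inequality \cite{be}, \cite{cl}.
It states that, for a probability density $F$ with respect to the normalised
area $dA$ on the sphere:
\[
\int F\log F\,dA\ge-2\iint F(x)F(x')\log[x,x']\,dA\,dA-1\,.
\]
Take $j\ge2$ distinct points $z_1,\ldots,z_j$, and let $\delta_i$ be the distance
from $z_i$ to its nearest neighbour among them. The open chordal balls of radius
$\delta_i/2$ about the $z_i$ are disjoint and have area $\delta_i^2/4$. Let $F$
spread mass $1/j$ uniformly over each of them. Points in the $i$-th and $i'$-th
ball are at distance at most $2[z_i,z_{i'}]$ if $i\ne i'$, and at most $\delta_i$
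if $i=i'$. The inequality therefore gives:
\begin{equation}\label{hls}
\avg_i\log\frac1{\delta_i}\ge\avg_{i\ne i'}\log\frac1{[z_i,z_{i'}]}+\frac12\log j-C\,.
\end{equation}

For the proposition we may assume that $L$ is an even integer with $L\geq 4$.
Keeping $Z$ and $\nu$ fixed and averaging over the subsets of $L$ points, we may
also assume that $n=L$. Choose a balanced coordinate, and put
$J=\int_{\mathrm{small}}(n_U-1)^+dU$. For any ordering of the points,
$(n_U-1)^+$ counts the $x_j$ in $U$ which have a predecessor in $U$. So by (C1):
\[
J\ge-\sum_{j=2}^n\log\min_{i<j}\,[x_i,x_j]-Cn\,.
\]
Average over all orderings, and apply (\ref{hls}) to the first $j$ points. This
gives:
\[
J\ge(n-1)\bar I+\tfrac12n\log n-Cn\,.
\]
On the other hand $n_U\le2n/3$ on small cells, so that (C1) gives
$J\ge\frac32(n-1)\bar I-Cn$. Adding these inequalities with weights
$(n-3)/(n-1)$ and $2/(n-1)$, we get $J/n-\bar I\ge\frac12\log n-C$. Now apply
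Lemma~\ref{blocks} with $T=2$, and multiply by $(n-1)/n$.
\end{proof}

\section{Points of small height}\label{small}

Let $X$ be defined over a number field, and let $P_1,\ldots,P_n$ be
non-Weierstrass points with distinct $x$-coordinates. We enlarge the field so
that the $P_i$ and the $w_k$ are rational. At each place we choose a coordinate,
taking the given coordinate $x$ at almost all places. The quantities of
Section~\ref{harmonic} then vanish at almost all places. \emph{From now on
$e_i$, $G_{ij}$, $(b_i\,|\,b_j)$, $W_0$ and $W$ denote their sums $\sum_v$.} Put
$h_i=\hh(P_i)$, and let $\bar h$ be the mean of the $h_i$.

\begin{prop}\label{sums}
After replacing $n_0$ by a suitable multiple, the following statements hold:
\begin{itemize}
\item[(i)] $e_i\le2h_i+W+C$, and $G_{ij}+(b_i\,|\,b_j)=W_0$ for $i\ne j$;
\item[(ii)] there is a symmetric matrix $(M_{ij})$ with $0\le M_{ii}\le h_i+C$,
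and $|M_{ij}|\le G_{ij}/2$ for $i\ne j$, such that $(M_{ij}-P_i\cdot P_j)$ is
positive semidefinite;
\item[(iii)] $(\omega,\omega)_a\le Cg^2W$;
\item[(iv)] if $n\le N$ is a multiple of $n_0$ and all coordinates are balanced,
then $W+\bar G\le C(\bar h+1)/n$.
\end{itemize}
\end{prop}

\begin{proof}
Statements (i) and (iii) follow by summing Proposition~\ref{local} over the
places, using (\ref{global}) and the product formula. For (ii) take
$M_{ij}=P_i\cdot P_j+\frac12\sum_vV_v(P_i,P_j)$. The diagonal is bounded by
Proposition~\ref{local}(ii). For $i\ne j$, formula (\ref{global}) and
Lemma~\ref{decomp} give
$2M_{ij}=\sum_v(\tilde G_v(\sigma P_i,P_j)-\tilde G_v(P_i,P_j))$, which is at
most $G_{ij}$ in absolute value. Finally, summing Proposition~\ref{main} gives
$W+\bar G\le C(\bar e+1)/n$, because $\sum_v\bar\KK_v=0$. With (i) this yields
(iv) for $n_0$ large enough.
\end{proof}

\begin{proof}[Proof of Theorem B]
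Let $C_0$ be a large constant with $C_0\Phi(t)\le g$, and suppose that there are
more than $C_0\Phi(t)$ points as in the theorem. We can then choose $n$ of them
with distinct $x$-coordinates, where $n$ is a multiple of $n_0$ and
$C_0\Phi(t)/4\le n\le g$. Take balanced coordinates.

Let $\bar P$ be the mean of the vectors $P_i-w$. By (ii) and (iv) of
Proposition~\ref{sums}:
\[
\bar P\cdot\bar P\le(\bar h+C)/n+\bar G/2\le C(\bar h+1)/n\,.
\]
The variance $\bar h-\bar P\cdot\bar P$ of these vectors is at most the mean of
the $\hh(P_i-\alpha)$, hence at most $t$. Since $n\ge C_0(1+t)/4$, it follows
for large $C_0$ that $\bar h\le t+1$. Then (iv) and (i) give
$W+\bar G\le C(t+1)/n\le1$ and $\bar e\le2t+C$.

Sum Proposition~\ref{arch} with $L=n/(t+1)$ over the archimedean places. The
other places contribute non-negatively to $\bar e$ and $\bar G$, so:
\[
\tfrac12\log\frac{n}{t+1}\le\bar e+L\bar G+C\le2t+C\,.
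\]
Thus $n\le C\Phi(t)$, with $C$ independent of $C_0$. This is a contradiction for
$C_0>4C$.
\end{proof}

In particular $e(X)\ge\frac14\log(g/\log g)-C$, which is one half of the
Corollary. The other half is Theorem C(i).

\section{Connection with Latt\`es maps}\label{lattes}

In this section we prove Theorem C. We start with an upper bound for the height.

\begin{lem}\label{upper}
Suppose that $x=x(P)$ and the branch points are finite. For each place $v$ let
$\Omega_v$ be a domain containing $x$ over which the double cover is trivial. We
assume that $\Omega_v$ is a disc if $v$ is finite, and is regular for the
Dirichlet problem if $v$ is infinite. Let $\rho_v$ be its conformal radius at
$x$, and assume that $\rho_v=1$ for almost all $v$. Then
$2\hh(P)\le-\sum_v\log\rho_v$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{decomp} to the Green's function of $\Omega_v$. As $Q\to P$ we
have $\tilde G(\sigma P,Q)=0$ and $G(x,x')=\log(\rho_v/|x-x'|)+o(1)$, while
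$V(P,P)\ge0$. So (\ref{limit}) gives:
\[
2\lambda_v(P)\le\lim_{x'\to x}\bigl(\KK_v(x,x')+\log|x-x'|_v\bigr)-\log\rho_v\,.
\]
By (\ref{defK}) and the product formula, the limits sum to zero.
\end{proof}

One can always take a disc of radius $\min_k|x-a_k|_v$, multiplied by $|4|_v$ if
$v$ is finite. Indeed, $\sqrt{1+z}$ converges on the corresponding disc.

Let $E$ be the elliptic curve $y^2=u^3-u$, which has good reduction outside $2$.
Put $\ell_v(S)=\frac12\log^+|u(S)|_v$. We write $c_v$ for a quantity that is
$O(1)$ if $v$ divides $2$ or $\infty$, and zero otherwise. We recall the
following standard facts, valid whenever the terms are finite:
\begin{itemize}
\item[(E1)] $-\log[u(S),u(T)]_v=\ell_v(S+T)+\ell_v(S-T)+c_v$;
\item[(E2)] $\min(\ell_v(S+T),\ell_v(S-T))\le\ell_v(2S)+c_v$;
\item[(E3)] $\ell_v(S)\le\max(0,\ell_v(mS)+\log|m|_v)+c_v$ if $v\mid2\infty$, and
$\ell_v(S)\le\ell_v(mS)$ for the other $v$;
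\item[(E4)] $\sum_v\ell_v$ differs from the canonical height of $E$ by $O(1)$.
\end{itemize}
Here (E1) is the functoriality of Weil functions. At finite places, (E2) and
(E3) follow from the formal group and its logarithm. At infinite places they
hold because $\ell_v$ is $-\log$ of the flat distance to the origin, up to
$O(1)$. Let $F_m$ be the Latt\`es map defined by $F_m(u(S))=u(mS)$.

\begin{prop}\label{construction}
Let $j$ be a sufficiently large integer, and let $m$ be a multiple of $4^j$ with
$16^j\le m\le16^{j+1}$. Let $\Sigma$ be a non-empty finite set of numbers
$2^{-j}\zeta$, with $\zeta$ a root of unity. Let $X$ be a hyperelliptic curve
whose branch locus is obtained from $F_m^{-1}(\Sigma)$ by deleting at most
$2m^{3/2}$ points. Suppose that $u(S_0)=\infty$, or that $\Sigma=\{2^{-j}\}$ and
$u(S_0)-2^{-j}$ is a root of unity. Then for at least half of the $m^2$ solutions
of $mS=S_0$, the points $P$ above $u(S)$ are non-Weierstrass and satisfy:
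\[
\hh(P)\le\tfrac12\log m-\tfrac14\log j+C\,.
\]
\end{prop}

\begin{proof}
Let $mS=S_0$ and $2S\ne0$, and let $T$ satisfy $u(mT)\in\Sigma$. The chordal
distance from $u(S_0)$ to $u(mT)$ is $1$ at odd places, at least $1/C$ at
infinite places, and at least $4^{-j}\ge|m|_v$ at places above $2$. By (E1) and
(E3) we get $\ell_v(S\pm T)\le\eps_v\log m+c_v$. By (E1) and (E2), the discs
described after Lemma~\ref{upper} therefore have:
\begin{equation}\label{crude}
-\log\rho_v\le\ell_v(2S)+\eps_v\log m+c_v\,.
\end{equation}
The Weil height of $u(S_0)$ is $O(j)$, so $\sum_v\ell_v(2S)=O(1)$ by (E4). It
remains to gain $\frac12\log j-C$ in (\ref{crude}) at most of the infinite
places.

Fix such a place $v$, and write $E(\mathbb{C})=\mathbb{C}/\Lambda$ using the
differential $du/2y$. Call $S$ \emph{good} at $v$ if the disc of radius
$2\sqrt j/m$ about $S$ contains no point of $E[2]$ and no point above a deleted
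branch point. At most $Cjm^{3/2}$ of the $m^2$ solutions are not good at $v$. So
for at least half of the solutions, the infinite places where $S$ is not good
have total weight at most $Cj/\sqrt m$. For large $j$ these solutions have
$2S\ne0$.

Suppose that $S$ is good at $v$, and parametrise the disc as $S+z/m$ with
$|z|<2\sqrt j$. The function $u$ is finite and injective on it. As $u$ has a
double zero at the point $(0,0)$ of $E$, the points $T$ with $u(mT)\in\Sigma$ lie
within distance $\theta=C2^{-j/2}$ of a translate $\Lambda'$ of $\Lambda$ in the
$z$-plane. There are exactly $2\#\Sigma$ of them near each point of $\Lambda'$.
Since $|u(S_0)|\ge\frac12$, the set $\Lambda'$ has distance at least $1/C$ from
$0$.

Let $\Omega$ be the disc $|z|<\sqrt j$ with the closed discs of radius $\theta$
about $\Lambda'$ removed. Each hole contains an even number of branch points, so
the cover is trivial over $u(\Omega)$. Comparison with the annulus
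$\theta<|z-z_0|<3\sqrt j$ shows that the hole about $z_0\in\Lambda'$ has harmonic
measure at most $(C/j)\log(3\sqrt j/|z_0|)$, seen from $0$. If $\rho$ is the
conformal radius of $\Omega$ at $0$, then $\log(\sqrt j/\rho)$ is the integral of
$\log(\sqrt j/|z|)$ against harmonic measure. Hence:
\[
\log\frac{\sqrt j}{\rho}\le\frac Cj\sum_{z_0\in\Lambda',\ |z_0|<2\sqrt j}
\log^2\frac{3\sqrt j}{|z_0|}\le C\,.
\]
The conformal radius of $u(\Omega)$ at $u(S)$ is $\rho_v=|2y(S)|\rho/m$, and
$-\log|2y(S)|\le\ell_v(2S)+C$. We conclude that:
\[
-\log\rho_v\le\ell_v(2S)+\log m-\tfrac12\log j+C\,.
\]
Use this at the good infinite places and (\ref{crude}) at all other places. Since
$j\log j/\sqrt m=O(1)$, Lemma~\ref{upper} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem C]
For (i) we may assume that $g$ is large, since on any fixed curve the points
whose $x$-coordinate is a root of unity have bounded height. Choose $j$ with
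$16^j\le\sqrt N<16^{j+1}$, and let $m$ be the least multiple of $4^j$ with
$m^2\ge N$. Then $m^2-N\le2m^{3/2}$. Take $\Sigma=\{2^{-j}\}$. The set
$F_m^{-1}(\Sigma)$ has $m^2$ elements, and we delete $m^2-N$ of them. Letting
$u(S_0)-2^{-j}$ run over the roots of unity, we obtain infinitely many points of
height at most $\frac14\log g-\frac14\log\log g+C$.

For (ii) take $m=16^j$ and $S_0=0$, let $\Sigma$ be arbitrarily large, and delete
nothing. We obtain at least $m^2/4$ points of height at most
$t_j=\frac12\log m-\frac14\log j+C$, and $\Phi(t_j)\le Cm^2$. As $t_j\to\infty$
with bounded increments, (ii) follows.
\end{proof}

\section{Subgroups of finite rank}\label{rank}

We need two results of Yu, Yuan and Zhou. By \cite[Theorem~1.2]{yyz}, the number
of points counted in Theorem D is at most:
\begin{equation}\label{yyzcount}
10^{13}g^8\bigl(1+5/(4\sqrt g)\bigr)^r\,.
\end{equation}
Their quantitative Vojta inequality \cite[Theorem~1.9]{yyz} says, in our
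normalisation, that for points $P,Q$ over $\Qbar$:
\begin{equation}\label{vojta}
\hh(P)\ge Cg^{14/3}(\omega,\omega)_a\,,\quad\hh(Q)\ge10^{10}g^5\hh(P)
\quad\Longrightarrow\quad\cos^2(P,Q)\le1.01/g\,.
\end{equation}
Here $\cos(P,Q)$ is the cosine of the N\'eron-Tate angle between $P-w$ and $Q-w$.
We have applied their bound to both $Q$ and $\sigma Q$ to control the sign.

\begin{proof}[Proof of Theorem D]
Bound (\ref{yyzcount}) proves the theorem if $g$ is bounded, and also if
$r>0.98g$, since $1+5/(4\sqrt g)<1.9$. So we fix a large multiple $A$ of $n_0$,
assume that $g$ is large in terms of $A$ and that $r\le0.98g$, and prove the
linear bound. The constants $C$ below do not depend on $A$.

Take finitely many of the points in question, at most one from each pair
$\{P,\sigma P\}$. By specialisation we may assume that everything is defined over
$\Qbar$. The vectors $P-w$ span a space of dimension at most $r'=r+1\le0.985g$.
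Put $n=Ar'$, and suppose that there are at least $n$ points.

Let $\mathcal{P}_0$ consist of the $n'$ points of least height, where $n'$ is the
largest multiple of $n_0$ not exceeding $\min(n,N)$. Thus $n'\ge n^{2/3}$. Let
$H$ be the maximum of $1$ and the heights in $\mathcal{P}_0$. Use coordinates
that are balanced for $\mathcal{P}_0$. By Proposition~\ref{sums}, the value $W'$
of $W$ for $\mathcal{P}_0$ is at most $CH/n'$, and
$(\omega,\omega)_a\le Cg^2H$. By Theorem B, at most $C$ points outside
$\mathcal{P}_0$ have height less than $H$. We divide the remaining points into
\emph{layers} $H_l\le\hh(P)<H_{l+1}$, where $H_l=Hg^{l/4}$ and $l\ge0$.

We claim that any $m\le n$ points $P_1,\ldots,P_m$ in one layer satisfy:
\begin{equation}\label{frob}
\sum_{i,j}\cos^2(P_i,P_j)\le Cm\,.
\end{equation}
Apply the constructions of Section~\ref{small} to the union of these points with
$\mathcal{P}_0$. Lemma~\ref{enlarge} and Proposition~\ref{sums}(i) give:
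\[
W\le CH/n'+C/N+CnN^{-2}(H_{l+1}+W)\,.
\]
As $n\le Ag$ and $g$ is large, this implies $W\le CH_l\,m^{-2/3}$. Put
$v_i=b_i/\sqrt{h_i}$ and $\eta=W/H_l\le Cm^{-2/3}$. For $i\ne j$ put
$\gamma_{ij}=\max(0,-(v_i\,|\,v_j))$, and put $\gamma_{ii}=0$. By
Proposition~\ref{sums}(i) we have $\|v_i\|\le C$ and, for $i\ne j$:
\[
(v_i\,|\,v_j)\le\eta\,,\qquad G_{ij}/\sqrt{h_ih_j}\le\gamma_{ij}+\eta\,.
\]
Expanding $\|\sum_iv_i\|^2\ge0$ gives $\sum_{i,j}\gamma_{ij}\le Cm+\eta m^2$. For
fixed $i$, the number $s_i=\sum_j\gamma_{ij}^2$ equals
$-(v_i\,|\,\sum_j\gamma_{ij}v_j)$. By the Cauchy-Schwarz inequality:
\[
s_i^2\le Cs_i+C\eta\Bigl(\sum_j\gamma_{ij}\Bigr)^2\,,\qquad\text{so that}\qquad
s_i\le C+C\sqrt\eta\,\sum_j\gamma_{ij}\,.
\]
Hence $\sum_is_i\le Cm+C\eta^{3/2}m^2\le Cm$. It follows that the matrix
$(M_{ij}/\sqrt{h_ih_j})$ from Proposition~\ref{sums}(ii) has squared
Hilbert-Schmidt norm at most $Cm$. This matrix dominates the positive
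semidefinite matrix $(\cos(P_i,P_j))$, and (\ref{frob}) follows.

For any $n$ of our points, the matrix of cosines has trace $n$ and rank at most
$r'$. Therefore $\sum_{i,j}\cos^2(P_i,P_j)\ge n^2/r'=An$. For large $A$,
inequality (\ref{frob}) thus shows that each layer has fewer than $n$ points.

Finally, group the layers with $l\ge28$ according to $l$ modulo $25$. Inequality
(\ref{vojta}) applies to any two points from different layers of the same group.
If a group contained $n$ points, then (\ref{frob}) and (\ref{vojta}) would give:
\[
An\le Cn+1.01\,n^2/g\le Cn+0.995\,An\,,
\]
which is impossible for large $A$. So there are at most $54n+C$ points in all.
Allowing for conjugate pairs doubles this number, and the theorem follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{br} M. Baker, R. Rumely, \emph{Potential theory and dynamics on the
Berkovich projective line}. Math. Surveys Monogr. 159, Amer. Math. Soc., 2010.

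\bibitem{be} W. Beckner, \emph{Sharp Sobolev inequalities on the sphere and the
Moser-Trudinger inequality}. Ann. of Math. 138 (1993), 213--242.

\bibitem{cl} E. Carlen, M. Loss, \emph{Competing symmetries, the logarithmic HLS
inequality and Onofri's inequality on $S^n$}. Geom. Funct. Anal. 2 (1992),
90--104.

\bibitem{de} A. Douady, C. Earle, \emph{Conformally natural extension of
homeomorphisms of the circle}. Acta Math. 157 (1986), 23--48.

\bibitem{frl} C. Favre, J. Rivera-Letelier, \emph{\'Equidistribution quantitative
des points de petite hauteur sur la droite projective}. Math. Ann. 335 (2006),
311--361.

\bibitem{fl} C. Fefferman, R. de la Llave, \emph{Relativistic stability of
matter I}. Rev. Mat. Iberoamericana 2 (1986), 119--213.

\bibitem{gu} J. Gu\`ardia, \emph{Jacobian Nullwerte, periods and symmetric
equations for hyperelliptic curves}. Ann. Inst. Fourier 57 (2007), 1253--1283.

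\bibitem{dj1} R. de Jong, \emph{Symmetric roots and admissible pairing}. Trans.
Amer. Math. Soc. 363 (2011), 4263--4283; arXiv:0906.2112.

\bibitem{dj2} R. de Jong, \emph{Local heights on Galois covers of the projective
line}. Acta Arith. 152 (2012), 51--70.

\bibitem{dj3} R. de Jong, \emph{Second variation of Zhang's $\lambda$-invariant
on the moduli space of curves}. Amer. J. Math. 135 (2013), 275--290.

\bibitem{dj4} R. de Jong, \emph{Special values of canonical Green's functions}.
arXiv:1207.2949.

\bibitem{liu} Q. Liu, \emph{Mod\`eles entiers des courbes hyperelliptiques sur un
corps de valuation discr\`ete}. Trans. Amer. Math. Soc. 348 (1996), 4577--4610.

\bibitem{lsw} N. Looper, J. Silverman, R. Wilms, \emph{A uniform quantitative
Manin-Mumford theorem for curves over function fields}. arXiv:2101.11593.

\bibitem{st} M. Stoll, \emph{Uniform bounds for the number of rational points on
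hyperelliptic curves of small Mordell-Weil rank}. J. Eur. Math. Soc. 21 (2019),
923--956.

\bibitem{th} A. Thuillier, \emph{Th\'eorie du potentiel sur les courbes en
g\'eom\'etrie analytique non archim\'edienne}. Thesis, Universit\'e de Rennes 1,
2005.

\bibitem{wi1} R. Wilms, \emph{New explicit formulas for Faltings'
delta-invariant}. Invent. Math. 209 (2017), 481--539.

\bibitem{wi2} R. Wilms, \emph{A uniform lower bound for the Zhang-Kawazumi
invariant and applications to the Bogomolov conjecture}. arXiv:2609.35736.

\bibitem{ya} K. Yamaki, \emph{Graph invariants and the positivity of the height
of the Gross-Schoen cycle for some curves}. Manuscripta Math. 131 (2010),
149--177.

\bibitem{yyz} J. Yu, X. Yuan, S. Zhou, \emph{Quantitativity on the number of
rational points in the Mordell conjecture}. arXiv:2602.01820.

\bibitem{zh1} S.-W. Zhang, \emph{Admissible pairing on a curve}. Invent. Math.
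112 (1993), 171--193.

\bibitem{zh2} S.-W. Zhang, \emph{Gross-Schoen cycles and dualising sheaves}.
Invent. Math. 179 (2010), 1--73.

\end{thebibliography}
\end{document}
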